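\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\complex}{\mathbb{C}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{The least Lipschitz constant of a stable homotopy class of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a class in the stable homotopy groups of spheres, other than zero and the classes of degree $\pm1$.
We show that the least Lipschitz constant of a map between unit spheres representing it
tends to exactly $2$ as the dimension grows.
The same constant separates linear from homotopical equivalence of vector bundles.
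Stable fibre homotopy equivalence of their sphere bundles through $L$-Lipschitz maps
amounts to stable isomorphism when $1\le L<2$,
and to ordinary stable fibre homotopy equivalence when $L>2$.
The upper bounds come from a deformation of Clifford multiplication.
\end{abstract}

\section{Introduction}
\subsection{Background}
All spheres in this paper are round, of radius $1$, and carry their intrinsic distance.
We write $\Lip(f)$ for the Lipschitz constant, or \emph{dilatation}, of a map $f$,
and $\Lip(\omega)$ for the minimum of $\Lip(f)$ over a homotopy class $\omega$.

This minimum is known for a few classes that contain a very symmetric map.
DeTurck, Gluck and Storm \cite{DGS} found it for the Hopf fibrations.
Wen \cite{Wen} showed that it is $\sqrt2$ for the multiplications of $\sphere^1$, $\sphere^3$ and $\sphere^7$.
Behind these results lies the problem of finding $\Lip(\omega)$ for a general class:
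the starting point of \cite{DGS} was Weinberger's question about maps
$\sphere^3\to\sphere^2$ of arbitrary Hopf invariant.

For maps between spheres the problem goes back to Olivier \cite{Oli}.
He and Gromov \cite{Gro78} proved that a self-map of degree $d$ with $|d|\ge2$ has Lipschitz constant at least $2$,
and Wen's lower bound rests on this fact.
The same bound holds for essential maps that lower the dimension.
Roitberg \cite{Roi} and Peng and Tang \cite{PT} studied the dilatation of stable classes.
The value $2$ is attained by some special maps,
such as the Hopf maps, $z\mapsto z^2$, and their joins;
see \cite{PT} for degree $4$ on $\sphere^3$.
The obvious map of degree $d$, the suspension of $z\mapsto z^d$,
has Lipschitz constant $|d|$ in every dimension.

\subsection{Main results}
We solve the problem for every class in the limit of high dimension.
For $\omega$ in the stable stem $\pi_k^s$ and $n\ge k+2$,
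let $\omega_n\in\pi_{n+k}(\sphere^n)$ be the corresponding class.
When $k=0$, the class $\omega$ is a degree.

\begin{thm}\label{main}
Let $\omega\in\pi_k^s$ be nonzero, with $\omega\ne\pm1$ if $k=0$.
Then $\Lip(\omega_n)$ is nonincreasing in $n$, and
\[
\lim_{n\to\infty}\Lip(\omega_n)=2 .
\]
\end{thm}

The construction also works in families.
Let $\mathcal M^k$ be the mapping telescope, under suspension, of the spaces of continuous maps
$\sphere^{n+k}\to\sphere^n$ with the uniform topology.
Let $\mathcal M^k_L$ be the telescope of the subspaces of $L$-Lipschitz maps.

\begin{thm}\label{family}
For every $L>2$ and $k\ge 0$, the inclusion $\mathcal M^k_L\subset\mathcal M^k$ is a weak homotopy equivalence.
\end{thm}

Below $2$, even families of maps of degree one are rigid.
Let $E$ and $E'$ be Euclidean vector bundles of the same rank over a finite CW complex.
Call them \emph{stably $L$-equivalent} if, for some $N$, there is a fibre homotopy equivalence of unit sphere bundles
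$\sphere(E\oplus\real^N)\to\sphere(E'\oplus\real^N)$ that is $L$-Lipschitz on each fibre.
No bound is imposed on a homotopy inverse.

\begin{thm}\label{bundle}
\leavevmode
\begin{enumerate}
\item[(a)] For $1\le L<2$, the bundles $E$ and $E'$ are stably $L$-equivalent
if and only if they are stably isomorphic.
\item[(b)] For $L>2$, they are stably $L$-equivalent
if and only if their sphere bundles are stably fibre homotopy equivalent.
\end{enumerate}
\end{thm}

Over $\sphere^4$, for example, there are infinitely many stable equivalence classes when $1\le L<2$,
and $24$ when $L>2$.

\begin{rem}
Composition gives bounds in the unstable settings of \cite{DGS} and \cite{Wen}.
Fix integers $d,d'$ and $\varepsilon>0$.
For large $n$, the $d$-th multiple of the Hopf projection onto $\complex P^n$ or $\mathbb H P^n$,
normalized to be a Riemannian submersion, has a $(2+\varepsilon)$-Lipschitz representative.
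For large odd $n$, composing with $(x,y)\mapsto y-2\ip xy x$ gives a map $\sphere^n\times\sphere^n\to\sphere^n$
of bidegree $(2d,d')$ and Lipschitz constant at most $2\sqrt5+\varepsilon$.
We do not claim that these two bounds are sharp.
\end{rem}

\begin{rem}
We do not determine which classes attain the value $2$ in some finite dimension.
The dimensions that we use are very large: each step of the proof raises the dimension exponentially.
\end{rem}

Gaining length by a small displacement into extra dimensions is an idea of Nash \cite{Nash}.
A related dimension-free phenomenon is Gromov's theorem \cite{Gro22}
that every closed manifold immerses in a high-dimensional unit ball with normal curvatures below $\sqrt3$,
a constant that Petrunin \cite{Pet} proved optimal.
We do not use these results.
The ingredient that allows us to reach $2$ is the identity behind Proposition \ref{deform}.

\section{Proof of Theorem \ref{main}}
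In this section $E$, $E'$ and $H$ are Euclidean spaces, $\dim E\ge2$, and $\sphere(E)$ is the unit sphere.
The suspension of $f:\sphere(E)\to\sphere(E')$ by $H$ is the map
$\Sigma^Hf:\sphere(E\oplus H)\to\sphere(E'\oplus H)$ given by
\[
\Sigma^Hf(x\cos\theta+u\sin\theta)=f(x)\cos\theta+u\sin\theta,
\qquad x\in\sphere(E),\ u\in\sphere(H),\ 0\le\theta\le\tfrac\pi2 .
\]
It satisfies $\Lip(\Sigma^Hf)\le\max\{1,\Lip(f)\}$.

\subsection{The lower bound}
This half of the theorem is classical.

\begin{prop}\label{lower}
Let $f:\sphere^m\to\sphere^n$.
If $m=n$ and $|\deg f|\ge2$, or if $m>n$ and $f$ is not null-homotopic, then $\Lip(f)\ge2$.
\end{prop}

\begin{proof}
The first case is the theorem of \cite{Oli,Gro78}.
In the second, the Borsuk--Ulam theorem gives a point $x$ with $f(x)=f(-x)$.
Every point of $\sphere^m$ is within $\pi/2$ of $x$ or $-x$.
If $\Lip(f)<2$, then $f$ misses $-f(x)$ and is null-homotopic.
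\end{proof}

\subsection{The upper bound: plan of the proof}
Fix $L>2$ and put $\delta=L^2-4$.
From now on
\[
H=\Lambda^*E\otimes E ,
\]
and $c$, $C$ denote positive constants that depend only on $L$.
It is essential that they do not depend on $\dim E$.
We shall show that one suspension by $H$ lowers every Lipschitz constant by a fixed factor, until it reaches $L$.

\begin{prop}\label{step}
There is a number $R>L$, depending only on $L$, with the following property.
For every $E$ there is a homotopy $\Psi_t$, $0\le t\le1$, of $O(E)$-equivariant self-maps of $\sphere(E\oplus H)$,
with $\Psi_0=\mathrm{id}$, such that every Lipschitz map $f:\sphere(E)\to\sphere(E')$ satisfies
\begin{align}
\Lip(\Sigma^Hf\circ\Psi_t)&\le\max\{L,\Lip(f)\}\quad\text{for all }t,\label{keep}\\
\Lip(\Sigma^Hf\circ\Psi_1)&\le\max\{L,\tfrac LR\Lip(f)\}.\label{drop}
\end{align}
\end{prop}

A projective map that pushes points away from the great sphere $\sphere(E)$
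already reduces the stretching due to $f$, except on $\sphere(E)$ itself.
Near $\sphere(E)$ the problem reduces to the positivity of a quadratic form $D_L$.
The steps are these.
\begin{enumerate}
\item Deform the linear map normal to $\sphere(E)$ from a multiple of the identity to Clifford multiplication,
and then on until it almost misses a fixed subspace of $H$. The form $D_2$ stays nonnegative.
\item Displace the image of $\sphere(E)$ into that subspace. This makes $D_L$ positive definite on $\sphere(E)$ as well.
\item Glue these maps together along the normal directions, and rescale.
\end{enumerate}

\subsection{Basic tools}
A \emph{pair} $(V,Y)$ consists of smooth maps $V:\sphere(E)\times H\to H$ and $Y:\sphere(E)\times H\to E$
with $Y(x,v)\perp x$.
They will describe the normal and the tangential part of a map near $\sphere(E)$.
For a tangent vector $(\xi,w)$ at $(x,v)$, let $dV$ and $dY$ be the derivatives in that direction, and set
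\begin{equation}\label{form}
D_L(V,Y)=4|w|^2-4|v|^2|\xi|^2-|dV|^2+L^2|V|^2|\xi|^2-\ip\xi{dY}.
\end{equation}
Formula \eqref{expand} below explains this definition.
Let $D_2$ be the same expression with $2$ in place of $L$, so that
\begin{equation}\label{split}
D_L(V,Y)=D_2(V,Y)+\delta|V|^2|\xi|^2 .
\end{equation}

These are quadratic forms in $(\xi,w)$, so it is enough to estimate them when $|\xi|=1$.
In that case we compute along the curve
\[
x(t)=x\cos t+\xi\sin t,\qquad v(t)=v+tw,
\]
and write $\xi(t)=x'(t)$, where a prime denotes $d/dt$.
Since $\xi'=-x$ is orthogonal to $Y$,
\begin{equation}\label{curve}
D_2(V,Y)=4\bigl(|v'|^2-|v|^2\bigr)-\bigl(|V'|^2-4|V|^2\bigr)-\ip\xi Y' .
\end{equation}

Our first examples come from the estimate that makes a norm-preserving multiplication $\sqrt2$-Lipschitz,
as in \cite{Wen}.

\begin{lem}\label{normed}
Let $U(x):H_1\to H_2$ be linear isometries between fixed subspaces of $H$,
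depending smoothly on $x\in\sphere(E)$, with $\|dU(\xi)\|\le|\xi|$ in the operator norm.
Then $D_2(\sqrt2\,Uv,0)\ge0$ for $v,w\in H_1$.
\end{lem}

\begin{proof}
For $V=\sqrt2\,Uv$ we have $|V|^2=2|v|^2$ and
\[
|dV|^2\le2(|w|+|v||\xi|)^2\le4|w|^2+4|v|^2|\xi|^2 .\qedhere
\]
\end{proof}

Write $v_j$ for the component of $v\in H$ in $\Lambda^jE\otimes E$, and $v_{\rm odd}$, $v_{\rm ev}$
for the sums over odd and even $j$.
The exterior product $x\wedge{}$ and its adjoint, the contraction $\iota_x$, act on the first factor of $H$.
Clifford multiplication $\gamma_x=x\wedge{}+\iota_x$ is symmetric, reverses parity, and satisfies $\gamma_x^2=|x|^2$.
Hence, for a unit vector $x$,
\[
J_xv=\gamma_xv_{\rm odd}-\gamma_xv_{\rm ev}
\]
defines an orthogonal complex structure.
Lemma \ref{normed} applies to $U(x)=\cos\varphi+\sin\varphi\,J_x$ for every $\varphi$.

\subsection{Clifford multiplication can be deformed}
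For $0\le\tau<1$ and odd $j\ge1$, put
\[
\tau_j=\frac{\tau}{1+(j-1)\tau},\qquad a_j=\sqrt{2+2\tau_j},\qquad b_j=\sqrt{2-2\tau_j}.
\]
These numbers satisfy
\begin{equation}\label{relations}
a_j^2+b_j^2=4,\qquad \frac1{a_j^2}+\frac1{b_{j+2}^2}=1 .
\end{equation}
Define
\[
A_\tau(x)v=\sum_{j\text{ odd}}\bigl(a_j\,x\wedge v_j+b_j\,\iota_xv_j\bigr)-\sqrt2\,\gamma_xv_{\rm ev}.
\]
Thus $A_0=\sqrt2\,J$.
Splitting $\Lambda^*E=\Lambda^*(x^\perp)\oplus x\wedge\Lambda^*(x^\perp)$ shows that the singular values of $A_\tau(x)$
are among the $a_j$, the $b_j$ and $\sqrt2$.
They therefore lie in $[b_1,a_1]$.
Define $Y_\tau(x,v)\perp x$ by requiring, for all $\xi\perp x$,
\[
\ip\xi{Y_\tau}=\sum_{j\text{ odd}}\Bigl(p_j\ip{\iota_xv_j}{\iota_\xi v_j}+q_j\ip{x\wedge\xi\wedge v_j}{v_{j+2}}\Bigr),
\]
where $p_j=4a_j^2-8$ and $q_j=4a_jb_{j+2}-8b_{j+2}/a_j$.
Note that $Y_0=0$.

We identify $\Lambda^0E\otimes E$ with $E$, and write
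\[
\alpha=\iota_xv_1\in E,\qquad \beta=\iota_\xi v_1\in E .
\]

\begin{prop}\label{deform}
For $|\xi|=1$,
\[
D_2(A_\tau v,Y_\tau)\ge2|\alpha'-2\beta|^2 .
\]
In particular $D_2(A_\tau v,Y_\tau)$ is a nonnegative form.
\end{prop}

\begin{proof}
The even part of $v$ is sent to odd degrees and the odd part to even degrees,
so their contributions to \eqref{curve} can be treated separately.
The even part contributes a nonnegative amount by Lemma \ref{normed}.

Let $P$ be the plane spanned by $x$ and $\xi$.
Neither $P$ nor $x\wedge\xi$ depends on $t$.
For odd $j$ write
\[
v_j=\sigma_j+x\wedge\alpha_j+\xi\wedge\beta_j+x\wedge\xi\wedge\rho_j ,
\]
where $\sigma_j,\alpha_j,\beta_j,\rho_j$ are functions of $t$ with values in $\Lambda^*(P^\perp)\otimes E$.
Here $\alpha_1=\alpha$, $\beta_1=\beta$ and $\rho_1=0$. Then
\begin{align}
A_\tau v_{\rm odd}&=\sum_j\bigl(b_j\alpha_j+a_j\,x\wedge\xi\wedge\beta_j\bigr)
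+\sum_j\bigl(a_j\,x\wedge\sigma_j+b_{j+2}\,\xi\wedge\rho_{j+2}\bigr),\label{blocks}\\
\ip\xi{Y_\tau}&=\sum_jp_j\ip{\alpha_j}{\beta_j}+\sum_jq_j\ip{\sigma_j}{\rho_{j+2}} .\notag
\end{align}
The bracketed terms in \eqref{blocks} lie in mutually orthogonal subspaces that do not depend on $t$.
So \eqref{curve} splits into a block for each $(\alpha_j,\beta_j)$ and a block for each $(\sigma_j,\rho_{j+2})$.

\textbf{The first kind of block.}
By the first relation in \eqref{relations}, $8+p_j=4a_j^2$ and $8-p_j=4b_j^2$.
The block is
\begin{align*}
&4\bigl(|\alpha_j'-\beta_j|^2+|\beta_j'+\alpha_j|^2-|\alpha_j|^2-|\beta_j|^2\bigr)\\
&\qquad-b_j^2\bigl(|\alpha_j'|^2-4|\alpha_j|^2\bigr)-a_j^2\bigl(|\beta_j'|^2-4|\beta_j|^2\bigr)-p_j\ip{\alpha_j}{\beta_j}'\\
&=a_j^2|\alpha_j'-2\beta_j|^2+b_j^2|\beta_j'+2\alpha_j|^2 .
\end{align*}

\textbf{The second kind of block.}
Abbreviate $\sigma_j,\rho_{j+2},a_j,b_{j+2},q_j$ to $\sigma,\rho,a,b,q$.
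The block is
\begin{align*}
&4\bigl(|\sigma'|^2+|\rho'|^2-|\sigma|^2-|\rho|^2\bigr)-|a\sigma'-b\rho|^2-|b\rho'+a\sigma|^2\\
&\qquad+4a^2|\sigma|^2+4b^2|\rho|^2-q\ip\sigma\rho'\\
&=(4-a^2)|\sigma'|^2+(2ab-q)\ip{\sigma'}\rho+(3b^2-4)|\rho|^2\\
&\qquad+(4-b^2)|\rho'|^2-(2ab+q)\ip{\rho'}\sigma+(3a^2-4)|\sigma|^2 .
\end{align*}
The second relation in \eqref{relations} reads $a^2+b^2=a^2b^2$, and gives
\begin{align*}
2ab-q&=2(4-a^2)\,b/a, & 3b^2-4&=(4-a^2)\,b^2/a^2,\\
2ab+q&=2(4-b^2)\,a/b, & 3a^2-4&=(4-b^2)\,a^2/b^2 .
\end{align*}
So the block equals
\[
(4-a^2)\Bigl|\sigma'+\frac ba\rho\Bigr|^2+(4-b^2)\Bigl|\rho'-\frac ab\sigma\Bigr|^2 .
\]

All blocks are thus nonnegative.
The first block with $j=1$ gives the stated bound, since $a_1^2\ge2$.
\end{proof}

The degree zero component of $A_\tau v$ is $b_1\alpha$, and $b_1\to0$ as $\tau\to1$.
We stop the deformation a little before that. Put
\[
\kappa=\frac{2\delta}{\delta+8},\qquad b_*^2=\frac\kappa9,\qquad \tau_*=1-\frac{b_*^2}2 ,
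\]
so that $b_1=b_*>0$ when $\tau=\tau_*$.
Follow the path $(\sqrt2(\cos\varphi+\sin\varphi\,J),0)$ for $0\le\varphi\le\pi/2$,
and then the path $(A_\tau,Y_\tau)$ for $0\le\tau\le\tau_*$.
After a reparametrization that is stationary near the junction, this is a smooth path
$(A^s,Y^s)$, $0\le s\le1$, from $(\sqrt2\,\mathrm{id},0)$ to $(A_{\tau_*},Y_{\tau_*})$.

We have $0\le\tau_j\le\tau_*<1$ and $0\le d\tau_j/d\tau\le1$.
So $a_j,b_j,p_j,q_j$ and their $\tau$-derivatives are bounded independently of $j$.
Moreover $x\wedge{}$ and $\iota_x$ have norm at most $|x|$, and the grading of $H$ is orthogonal.
Writing $r=|v|$, we obtain
\begin{equation}\label{bounds}
\begin{gathered}
b_*^2r^2\le|A^sv|^2\le(4-b_*^2)r^2,\qquad |d(A^sv)-A^sw|\le Cr|\xi|,\qquad |\partial_sA^sv|\le Cr,\\
|Y^s|+|\partial_sY^s|\le Cr^2,\qquad |dY^s|\le Cr(|w|+r|\xi|).
\end{gathered}
\end{equation}

\begin{lem}\label{strict}
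For all $s$, we have $D_L(A^sv,Y^s)\ge c\,(|w|^2+r^2|\xi|^2)$.
\end{lem}

\begin{proof}
By Lemma \ref{normed} and Proposition \ref{deform}, $D_2\ge0$ along the path.
Hence \eqref{split} gives $D_L\ge\delta b_*^2r^2|\xi|^2$.
Directly from \eqref{form} and \eqref{bounds},
\[
D_L\ge b_*^2|w|^2-Cr|\xi||w|-Cr^2|\xi|^2\ge\tfrac12b_*^2|w|^2-Cr^2|\xi|^2 .
\]
Add a small multiple of this inequality to the previous one.
\end{proof}

\subsection{The great sphere can be displaced}
The forms in Lemma \ref{strict} degenerate at $v=0$, which is where we need a gain.
Regard $x$ as an element of $\Lambda^0E\otimes E\subset H$, let $\alpha^\perp=\alpha-\ip\alpha xx$, and put
\[
V^*=A^1v-b_*x,\qquad Y^*=Y^1+8b_*^2\alpha^\perp .
\]

\begin{prop}\label{gain}
$D_L(V^*,Y^*)\ge c\,\bigl(|w|^2+(1+r^2)|\xi|^2\bigr)$.
\end{prop}

\begin{proof}
Let $|\xi|=1$.
In passing from $A^1v$ to $V^*$ only the degree zero component changes, from $b_*\alpha$ to $b_*(\alpha-x)$.
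By \eqref{curve},
\begin{align*}
D_2(V^*,Y^*)-D_2(A^1v,Y^1)
&=b_*^2\bigl(2\ip{\alpha'}\xi-8\ip\alpha x+3\bigr)-8b_*^2\ip\alpha\xi'\\
&=b_*^2\bigl(3-6\ip{\alpha'}\xi\bigr).
\end{align*}
The term $a_1\,x\wedge\xi\wedge\beta$ in \eqref{blocks} shows that $|V^*|^2\ge2|\beta|^2$.
The Cauchy--Schwarz inequality gives
\[
|\alpha'|^2\le\bigl(|\alpha'-2\beta|+2|\beta|\bigr)^2
\le\Bigl(\frac12+\frac4\delta\Bigr)\bigl(2|\alpha'-2\beta|^2+\delta|\beta|^2\bigr),
\]
and $\frac12+\frac4\delta=\frac1\kappa$.
Using \eqref{split} and Proposition \ref{deform}, we find
\begin{align*}
D_L(V^*,Y^*)&\ge\kappa|\alpha'|^2-6b_*^2|\alpha'|+3b_*^2+\tfrac\delta2|V^*|^2\\
&\ge3b_*^2-\frac{9b_*^4}\kappa+\tfrac\delta2|V^*|^2
=2b_*^2+\tfrac\delta2|V^*|^2 .
\end{align*}
Since $b_*r\le|A^1v|\le|V^*|+b_*$, it follows that $D_L\ge c(1+r^2)|\xi|^2$ for all $(\xi,w)$.
As in Lemma \ref{strict}, we also have $D_L\ge\frac12b_*^2|w|^2-C(1+r^2)|\xi|^2$.
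These two inequalities combine to give the result.
\end{proof}

\subsection{The pieces can be glued}

\begin{prop}\label{glue}
There are a constant $K$, depending only on $L$, and an $O(E)$-equivariant pair $(V,Y)$ such that:
\begin{enumerate}
\item for $|v|\ge K$, we have $V=\sqrt2\,v$ and $Y=0$;
\item for $|v|\le K$, the maps $V$, $Y$ and their differentials have norm at most $C$, and
$D_L(V,Y)\ge c\,(|\xi|^2+|w|^2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $K_1\ge1$ and $0<\eta\le1$ be constants to be chosen.
Take a smooth function $\chi$ with values in $[0,1]$, equal to $1$ for $r\le K_1$ and to $0$ for $r\ge2K_1$,
with $|d\chi/dr|\le2/K_1$.
Take a smooth function $s$ with values in $[0,1]$, equal to $1$ for $r\le2K_1$ and to $0$ for $r\ge K$,
with $r|ds/dr|\le\eta$.
This is possible with $K=2K_1e^{2/\eta}$. Set
\[
V=A^{s(r)}v-\chi(r)\,b_*x,\qquad Y=Y^{s(r)}+8b_*^2\chi(r)\,\alpha^\perp .
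\]
Only the positivity of $D_L$ needs checking.
For $r\le K_1$ it is Proposition \ref{gain}.
Elsewhere put $M=|w|+r|\xi|$, and note that $|\xi|\le M/r$.

For $K_1\le r\le2K_1$, compare $(V,Y)$ with $(A^1v,Y^1)$.
The quantities $V$, $dV$ and $dY$ change by at most $C$, $CM/r$ and $CM$ respectively.
So $D_L$ changes by at most $CM^2/K_1$.

For $r\ge2K_1$, compare with $(A^sv,Y^s)$, where $s$ is frozen at its value at the given point.
By \eqref{bounds}, $dV$ and $dY$ change by at most $C\eta|w|$ and $C\eta r|w|$.
So $D_L$ changes by at most $C\eta M^2$.

The constants in these two comparisons do not depend on $K_1$ or $\eta$.
By Lemma \ref{strict}, the unperturbed forms are at least $cM^2$.
It remains to choose $K_1$ large and $\eta$ small, in terms of $L$ only.
\end{proof}

\subsection{Proof of the upper bound}

\begin{proof}[Proof of Proposition \ref{step}]
Write $[z]=z/|z|$.
The map $(x,v)\mapsto[x+v]$ identifies $\sphere(E)\times H$ with the complement of $\sphere(H)$ in $\sphere(E\oplus H)$.
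In these coordinates $\Sigma^Hf[x+v]=[f(x)+v]$, and the round metric is $g=g_1+g_2$, where
\[
g_1=\frac{|dx|^2}{1+|v|^2},\qquad g_2=\frac{|dv|^2}{1+|v|^2}-\frac{\ip v{dv}^2}{(1+|v|^2)^2}.
\]
Suppose that a continuous map $\Psi$ restricts to a smooth self-map of this complement, and that
\begin{equation}\label{metric}
\ell^2\,\Psi^*g_1+\Psi^*g_2\le L^2g
\end{equation}
for some $\ell>0$.
Then $\Sigma^Hf\circ\Psi$ multiplies the length of a curve avoiding $\sphere(H)$ by at most
$L\max\{1,\Lip(f)/\ell\}$.
Since $\sphere(H)$ has codimension at least $2$, this number bounds $\Lip(\Sigma^Hf\circ\Psi)$.
So we need \eqref{metric} with $\ell=L$ throughout the homotopy, and with $\ell=R$ at its end.

\textbf{The first half of the homotopy} consists of the projective maps
$P_\mu[x+v]=[x+\mu v]$, for $1\le\mu\le\mu_*=L/\sqrt2$.
In polar coordinates on $H$,
\[
g_2=\frac{dr^2}{(1+r^2)^2}+\frac{r^2}{1+r^2}\,g_{\sphere(H)} .
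\]
Hence
\begin{equation}\label{projective}
P_\mu^*g_1=\frac{1+r^2}{1+\mu^2r^2}\,g_1\le g_1,\qquad P_\mu^*g_2\le\mu^2g_2\le L^2g_2 ,
\end{equation}
and \eqref{metric} holds with $\ell=L$.

\textbf{The second half} uses the pair of Proposition \ref{glue}.
For small $\varepsilon>0$ define
\[
\Phi_\varepsilon[x+\varepsilon v]=\Bigl[X+\frac{\varepsilon L}2V(x,v)\Bigr],
\qquad X=\Bigl[x+\frac{\varepsilon^2}8Y(x,v)\Bigr].
\]
Outside the tube $\{[x+\varepsilon v]:|v|\le K\}$ this map equals $P_{\mu_*}$, so it extends over $\sphere(H)$.
It depends continuously on $\varepsilon$ and tends uniformly to $P_{\mu_*}$ as $\varepsilon\to0$.

Inside the tube, evaluate all forms on the tangent vector $(\xi,\varepsilon w)$ at $(x,\varepsilon v)$,
and put $Q=|\xi|^2+|w|^2$.
Since $Y\perp x$, the vector $x+\varepsilon^2Y/8$ has length at least $1$.
Therefore $|dX|\le|\xi+\varepsilon^2dY/8|$, and for $\varepsilon\le1$,
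\begin{align*}
g&\ge|\xi|^2+\varepsilon^2\bigl(|w|^2-|v|^2|\xi|^2\bigr)-C\varepsilon^4Q,\\
\Phi_\varepsilon^*g_1&\le|\xi|^2+\frac{\varepsilon^2}4\bigl(\ip\xi{dY}-L^2|V|^2|\xi|^2\bigr)+C\varepsilon^4Q,\\
\Phi_\varepsilon^*g_2&\le\frac{\varepsilon^2L^2}4|dV|^2 .
\end{align*}
Combining these gives
\begin{equation}\label{expand}
L^2g-L^2\Phi_\varepsilon^*g_1-\Phi_\varepsilon^*g_2\ge\frac{\varepsilon^2L^2}4D_L(V,Y)-C\varepsilon^4Q .
\end{equation}
By Proposition \ref{glue} there are $\varepsilon_0,c_0>0$, depending only on $L$, such that for $\varepsilon\le\varepsilon_0$
the right side is at least $c_0\varepsilon^2Q$, and also $\Phi_\varepsilon^*g_1\le2Q$.
Thus every $\Phi_\varepsilon$ with $\varepsilon\le\varepsilon_0$ satisfies \eqref{metric} with $\ell=L$.

End the homotopy at $\Psi_1=\Phi_{\varepsilon_0}$, and define $R>L$ by
\[
R^2=\min\Bigl\{L^2+\frac{c_0\varepsilon_0^2}2,\ L^2\,\frac{1+\mu_*^2K^2\varepsilon_0^2}{1+K^2\varepsilon_0^2}\Bigr\}.
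\]
Then \eqref{metric} holds with $\ell=R$ inside the tube by \eqref{expand},
and outside it by \eqref{projective}.
All the maps used are $O(E)$-equivariant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{lower}, $\Lip(\omega_n)\ge2$.
Suspension then shows that $\Lip(\omega_{n+1})\le\Lip(\omega_n)$.

Let $L>2$ and let $f$ be a Lipschitz representative of $\omega$.
The map $\Sigma^Hf\circ\Psi_1$ is homotopic to a suspension of $f$, so it also represents $\omega$.
Repeat the construction with $E\oplus H$ in place of $E$, and so on.
The number $R$ is the same at every step.
After $i$ steps the Lipschitz constant is at most $\max\{L,(L/R)^i\Lip(f)\}$, which equals $L$ for large $i$.
Since $L>2$ was arbitrary, the limit is $2$.
\end{proof}

\section{Families above the threshold}
The maps $\Psi_t$ do not depend on $f$, so they can be applied to any uniformly Lipschitz family.
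To produce such families we use the smoothing
\[
\bar f(x)=\int_{\sphere(E)}\psi(\ip xy)\,f(y)\,dy\in E' ,
\]
where $\psi\ge0$ is smooth, supported near $1$, and normalized so that the kernel has integral $1$.
Given a compact family of continuous maps, we can choose $\psi$ so that $|\bar f-f|\le1/2$ for all of them.
The maps $\bar f$ are then uniformly Lipschitz.
This operation commutes with isometries of $E$ and $E'$.

\begin{proof}[Proof of Theorem \ref{family}]
Let $f_p:\sphere^{n+k}\to\sphere^n$ be a family parametrized by a closed unit disc of any dimension,
with $\Lip(f_p)\le L$ on the boundary.
It suffices to deform a suspension of this family into the $L$-Lipschitz maps,
keeping the boundary maps $L$-Lipschitz throughout.

After a radial reparametrization of the disc, we may assume $\Lip(f_p)\le L$ for $|p|\ge1/2$.
Choose a continuous function $\chi$ with values in $[0,1]$, equal to $1$ for $|p|\le1/2$ and to $0$ on the boundary.
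Replace $f_p$ by $[(1-\chi(p))f_p+\chi(p)\bar f_p]$.
The new family is homotopic to the old one relative to the boundary, and it is uniformly Lipschitz.
Now apply Proposition \ref{step} repeatedly.
By \eqref{keep} the boundary maps remain $L$-Lipschitz.
By \eqref{drop} all the maps are $L$-Lipschitz after finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bundle}(b)]
One direction holds by definition.
For the other, we may stabilize and start with a fibre homotopy equivalence $f:\sphere(E)\to\sphere(E')$.
Replacing $f$ by $[\bar f]$ on each fibre makes it uniformly Lipschitz on the fibres.
By equivariance, the $\Psi_t$ define fibre-preserving self-maps of $\sphere(E\oplus H)$,
where $H$ is now the bundle $\Lambda^*E\otimes E$.
After finitely many steps we have a bundle $W$ and a fibre homotopy equivalence
$\sphere(E\oplus W)\to\sphere(E'\oplus W)$ that is $L$-Lipschitz on each fibre.
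Finally, suspend by a complement of $W$ in a trivial bundle.
\end{proof}

\section{Rigidity below the threshold}
The proof of Theorem \ref{bundle}(a) uses Wirtinger's inequality to turn a Lipschitz map into one with circle symmetry.

\begin{lem}\label{fourier}
Let $F:E\to E'$ be an $L$-Lipschitz map of Euclidean spaces, with $L<2$ and $|F(e)|=|e|$ for all $e$.
For $e\in E$ and $z\in E_\complex=E\otimes\complex$, let $u(t)=e+\operatorname{Re}(z\exp(it))$ and
\[
G(e,z)=\Bigl(\frac1{2\pi}\int_0^{2\pi}F(u(t))\,dt,\ \frac1\pi\int_0^{2\pi}F(u(t))\exp(-it)\,dt\Bigr)\in E'\oplus E'_\complex .
\]
Then $G$ vanishes only at the origin, and $G(e,0)=(F(e),0)$.
Moreover, $G$ commutes with complex conjugation and with multiplication by unit complex numbers in the second summand.
\end{lem}

\begin{proof}
If $G(e,z)=0$, the loop $F\circ u$ has no Fourier modes of order $0$ or $\pm1$.
The loop $u$ has no others. Hence
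\[
4\int|u|^2=4\int|F\circ u|^2\le\int|(F\circ u)'|^2\le L^2\int|u'|^2\le L^2\int|u|^2 ,
\]
which forces $u=0$.
The formula for $G(e,0)$ is immediate, and the symmetries come from reflecting and translating $t$.
\end{proof}

Let $\mathcal K$ denote Real equivariant $K$-theory with compact supports,
for the circle group with complex conjugation as its involution \cite{Ati,AS}.
Let $Z$ be a locally compact space with trivial action and involution.
Decomposition into weight spaces gives $\mathcal K(Z)=KO(Z)[\zeta,\zeta^{-1}]$,
where $\zeta$ is the standard character.
For a real vector bundle $W$ over $Z$, let the circle act on $W_\complex$ by scalars.
The Thom isomorphism theorem \cite[\S5]{Ati} states that multiplication by the Thom class $\lambda_W$
is an isomorphism $\mathcal K(Z)\to\mathcal K(W_\complex)$.
This class restricts to $\sum_i(-\zeta)^i[\Lambda^iW]$ on the zero section.

\begin{proof}[Proof of Theorem \ref{bundle}(a)]
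A stable isomorphism can be chosen to be isometric, which proves one direction.

Conversely, suppose that $E$ and $E'$ are stably $L$-equivalent over $B$, with $1\le L<2$.
Adding the same bundle to both changes neither the hypothesis nor the conclusion.
So we may assume that $E'$ is trivial, of rank $m$ divisible by $8$,
and that there is a fibre homotopy equivalence $f:\sphere(E)\to\sphere(E')$ that is $L$-Lipschitz on each fibre.
Its positively homogeneous extension $F:E\to E'$ preserves norms and is $L$-Lipschitz on each fibre.
Lemma \ref{fourier} gives an equivariant map
$G:E\oplus E_\complex\to E'\oplus E'_\complex$ over $B$ extending $F$.
It is positively homogeneous and vanishes only on the zero section, so it is proper.

By Bott periodicity, the compactly supported group $KO(E')$ of the total space
is a free $KO(B)$-module on one generator $y$.
Since $f$ is a fibre homotopy equivalence, $KO(E)$ is free on $F^*y$.
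Apply the Thom isomorphism with $Z$ the total space of $E$. It shows that
\[
G^*(\lambda_{E'}\,y)=\nu\,\lambda_E\,F^*y\qquad\text{for some }\nu\in KO(B)[\zeta,\zeta^{-1}].
\]
Restricting to $E$ and cancelling the free generator $F^*y$, we get
\[
(1-\zeta)^m=\nu\sum_{i=0}^m(-\zeta)^i[\Lambda^iE].
\]
The first and last coefficients of the sum are units of $KO(B)$.
Comparing the lowest and highest powers of $\zeta$ shows that $\nu$ does not involve $\zeta$, and then that $\nu=1$.
The coefficient of $\zeta$ now gives $[E]=m=[E']$ in $KO(B)$.
Thus $E$ and $E'$ are stably isomorphic.
\end{proof}

\end{document}
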